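# The bcc ground state of Dzugutov-type pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations and lattice sums indicate that the Dzugutov potential favors a bcc crystal at low pressure over the σ-phase and the dodecagonal quasicrystal [J. Roth and A. R. Denton, Phys. Rev. E **61**, 6845 (2000)]. Such calculations compare only finitely many structures. For an open set of parameters in Dzugutov's functional form, we prove that bcc minimizes the enthalpy among all configurations in three dimensions, throughout an interval of pressures starting at zero. It is the only periodic minimizer, and all Frank–Kasper crystals and quasicrystals lie above it by a uniform gap. Local bcc order persists at low temperatures. The parameters covered give steeper walls and a higher barrier than Dzugutov's own.

## I. Introduction

Dzugutov's pair potential consists of a repulsive core, a well and a barrier [1]. It was designed to prevent crystallization, yet its fluid was seen to freeze into a dodecagonal quasicrystal [2]. Roth and Denton [3] compared many candidate structures and concluded that the stable solid is bcc at low pressure and fcc at high pressure, the quasicrystal being only metastable. Simdyankin *et al.* [4] also found bcc below the σ-phase at zero temperature and pressure. A later genetic search [5] found three structures missing from these comparisons, with enthalpies below those of the accepted phases at some pressures. A list of candidates evidently cannot settle the question.

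Proofs of crystallization are scarce [6]. In the plane, pair potentials are known to produce the triangular lattice [7] and, with a well covering two neighbor shells, the square lattice [8]. In space, Flatley and Theil obtained fcc with the help of a three-body term [9]. The closest result for bcc is Sütő's [10]: for potentials with a nonnegative, compactly supported Fourier transform, bcc is the unique periodic ground state at one special density. Such potentials have infinite range. Recent proofs for Coulomb systems compare bcc with Bravais lattices [11] or with crystals having three sites per cell [12]. We know of no earlier proof that a finite-range pair potential selects bcc among all configurations.

Section II specifies the potentials, Sec. III develops the geometric and elastic estimates, and Sec. IV derives the results. We show that

1. the enthalpy of any configuration exceeds the bcc value by at least a constant times the sum of its squared local deviations from bcc;
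2. bcc is therefore the unique periodic ground state at low pressure, with a uniform gap to every Frank–Kasper structure; and
3. at temperature $T$, at most a fraction $O(T\ln(1/T))$ of the particles lack a bcc environment.

Section V discusses what remains open.

The separation into defect and elastic energies follows Theil [7]. Counting neighbors by solid angles goes back to Coxeter [13], and estimates by spherical caps to Fejes Tóth [14]. De Luca and Friesecke [15] applied the Gauss–Bonnet formula to planar bond graphs. The main new ingredient is a sharp bound of 14 on the mean coordination number.

## II. The Model

### A. The Interaction

Dzugutov's functional form is

$$\Phi(r)=A(r^{-m}-B)\,e^{c/(r-a)}\,\mathbf 1_{r<a}+B\,e^{d/(r-b)}\,\mathbf 1_{r<b}.\tag{1}$$

Let $\ell_2=2/\sqrt3$ and $\ell_3=\sqrt{8/3}$. These are the second and third neighbor distances of a bcc lattice with nearest-neighbor distance 1. Fix any $B\ge15$, let $m$ be large, and put

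$$A=1+\frac1B,\quad r_0=(Am)^{1/m},\quad a=\ell_2\Big(r_0+\frac1m\Big),\quad b=\ell_3r_0,\quad c=\frac1{ABm^2},\quad d=m^{-4}.\tag{2}$$

The potential then has a convex well of depth close to 1, followed by a barrier of height close to $B$. As for the original potential [3], the well holds the first two bcc shells.

Only the following properties are used. They involve a small number $\delta>0$, the pressure $P\in[0,\frac12]$, and a length $r_1$ with $|r_1-1|\le\delta$. We write $r_2=\ell_2r_1$ and $v=r_2^3/2$.

**(C1)** $\Phi\ge-1-\delta$ everywhere. Moreover $\Phi\ge1/\delta$ for $r<1-\delta$, $\Phi\ge14$ on $(\ell_2+\delta,\ell_3-\delta)$, $\Phi\ge0$ for $r>\ell_2+\delta$, and $\Phi=0$ for $r\ge\ell_3r_1$.

**(C2)** For $i=1,2$ we have $\Phi(r_i)\le-1+\delta$ and $|\Phi'(r_i)|\le4$. The equilibrium condition $4r_1\Phi'(r_1)+3r_2\Phi'(r_2)+3Pv=0$ holds.

**(C3)** For $i=1,2$ and $|r-r_i|\le\delta^{1/2}$,
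$$\Phi(r)\ge\Phi(r_i)+\Phi'(r_i)(r-r_i)+\delta^{-1/4}(r-r_i)^2 .$$

The Appendix shows that, for each small $\delta$ and all sufficiently large $m$, the potential (1)–(2) satisfies these conditions at every $P\in[0,\frac12]$, with $r_1$ depending on $P$. The same holds on an open set of the seven parameters.

We also treat the limiting **step potential**. It equals $+\infty$ for $r<1$, $-1$ on $[1,\ell_2]$, a constant $B\ge14$ on $(\ell_2,\ell_3)$, and $0$ for $r\ge\ell_3$. In this case $\delta=0$ and $r_1=1$.

The bcc crystal with nearest-neighbor distance $r_1$ has volume $v$ per particle and enthalpy per particle

$$h=4\Phi(r_1)+3\Phi(r_2)+Pv .$$

Until Sec. IV C, the letter $C$ and the symbol $O(\cdot)$ denote absolute constants, and $\delta$ is sufficiently small.

### B. Structural Analysis

The *bcc star* consists of a lattice site and its 14 neighbors, eight at distance $r_1$ (short bonds) and six at distance $r_2$ (long bonds). It is made of 24 congruent *bcc tetrahedra*. Each has two opposite long edges with dihedral angle $90^\circ$, and four short edges with dihedral angle $60^\circ$. Each of its solid angles is $\pi/6$.

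For a particle $x$, let $s(x)$ be the least $s\le1$ such that the particles within distance $3/2$ of $x$ can be matched one-to-one with a rotated bcc star centered at $x$, with displacements at most $s$. If there is no such matching, put $s(x)=1$.

The bcc Voronoi cell is a truncated octahedron, a simple polytope of circumradius $\sqrt5\,r_2/4<0.7$. Hence there is an absolute $s_0>0$ such that $s(x)<s_0$ forces the Voronoi cell of $x$ to be combinatorially a truncated octahedron. In a Frank–Kasper structure all Voronoi faces are pentagons or hexagons, so $s(x)\ge s_0$ at every site. This includes the A15, Z, H and σ phases and the square–triangle quasicrystals of Ref. [3].

Call a configuration *admissible* if every distance either lies in $[1-\delta,\ell_2+\delta]$ or is at least $\ell_3-\delta$. Pairs of the first kind are *bonds*, and $Z_x$ is the number of bonds at $x$. A *tetrahedron* $\tau$ of the configuration is a set of four mutually bonded particles. Its solid angle at $x$ is $\Omega_x(\tau)$, and $\Omega(\tau)$ is the sum of its four solid angles.

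## III. Theory

### A. Tetrahedra

Consider a tetrahedron with edges in $[1,\ell_2]$, rescaled so that its squared edge lengths lie in $[3,4]$. Let $\kappa_e$ be the cosine of the dihedral angle at the edge $e$. Let $D_e$ be the sum of the absolute differences between its six squared lengths and those of the bcc tetrahedron in which $e$ is long.

**Lemma 1.** *(a) $\frac5{78}D_e\le\kappa_e\le\frac7{13}$. (b) $\Omega(\tau)\ge2\pi/3$, with equality only for the bcc tetrahedron.*

*Proof.* Let $g$ and $g'$ be the squared lengths of $e$ and of the opposite edge. Let $p_i,q_i$ ($i=1,2$) be the squared distances from the other two vertices to the ends of $e$. Put $\zeta_i=p_i-q_i$ and $L=p_1+q_1+p_2+q_2$. Cylindrical coordinates about $e$ give

$$\kappa_e=\frac{M}{\sqrt{H_1H_2}},\qquad M=g(L-g-2g')-\zeta_1\zeta_2,\qquad H_i=2g(p_i+q_i)-g^2-\zeta_i^2 .$$

Here $27\le H_i\le13g$.

*Lower bound.* We have $D_e=(L-12)+(4-g)+(4-g')\le L-g-2g'$. Since $|\zeta_i|\le1$, also $|\zeta_1\zeta_2|\le(L-12)/2\le gD_e/6$. Thus $M\ge\frac56gD_e$, which proves the lower bound in (a).

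*Upper bound.* Define

$$E=2-|\zeta_1|-|\zeta_2|,\quad \nu=\big||\zeta_1|-|\zeta_2|\big|,\quad \mu_i=4-\max(p_i,q_i),\quad \mu=\mu_1+\mu_2 .$$

Then $0\le E\le2$, $\nu^2\le E(2-E)$ and $L=14+E-2\mu$. With $J=\frac12(\sqrt{H_1}-\sqrt{H_2})^2$,

$$G:=2M-\sqrt{H_1H_2}=g(L-g-4g')+\tfrac12(\zeta_1^2+\zeta_2^2)-2\zeta_1\zeta_2+J .$$

The first term is largest at $g=g'=3$, where it equals $3(E-1-2\mu)$. The next two together are at most $\frac34(2-E)^2-\frac14\nu^2$.

To bound $J$, use $|H_1-H_2|\le10\nu+16|\mu_1-\mu_2|$, together with $\nu\le1$ and $|\mu_1-\mu_2|\le\min(1,\mu)$. This gives

$$J\le\frac{(H_1-H_2)^2}{216}\le\tfrac12\nu^2+3\mu .$$

Consequently

$$G\le\tfrac34E^2+\tfrac14\nu^2-3\mu\le\tfrac12E(E+1)-3\mu .\tag{3}$$

Since $H_i$ increases with $g$, we have $H_i\ge39-7|\zeta_i|-12\mu_i\ge25+7E-12\mu$. As $E\le2$, the right side of (3) is at most $\frac E{26}(25+7E-12\mu)$. Therefore

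$$\kappa_e-\tfrac12=\frac{G}{2\sqrt{H_1H_2}}\le\frac E{52}\le\frac1{26},\tag{4}$$

which completes (a).

*Solid angles.* The outward unit normals satisfy $0\le|\sum n_i|^2=4-2\sum\kappa_e$, so $\sum\kappa_e\le2$. Also $\Omega(\tau)=2\pi-2\sum\arcsin\kappa_e$. We must therefore show that $\sum\arcsin\kappa_e\le2\pi/3$.

Suppose first that all $\kappa_e\le\frac12$. Convexity gives $\arcsin\kappa_e\le\frac\pi3\kappa_e$, and the bound follows. Equality requires $\sum\kappa_e=2$ and all $\kappa_e\in\{0,\frac12\}$. Some $\kappa_e$ then vanishes, and (a) identifies the bcc tetrahedron.

Otherwise, let the largest cosine be $\kappa_e=\frac12+t$ with $t>0$, and use the notation above for this edge. Then $G>0$, so $\mu<1$ by (3). We claim that $D_f\ge E$ for every edge $f$.

- If $f$ is $e$ or its opposite, then $D_f\ge L-12=2+E-2\mu\ge E$.
- For the other four edges, the reference tetrahedron has $|\zeta_1|=|\zeta_2|=1$. Hence $D_f\ge(1-|\zeta_1|)+(1-|\zeta_2|)=E$.

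By (a) and (4), all six cosines lie in $[3t,\frac12+t]$, and $t<\frac1{24}$. Their sum is at most 2, so they are weakly majorized by

$$\big(\tfrac12+t,\ \tfrac12+t,\ \tfrac12+t,\ \tfrac12-9t,\ 3t,\ 3t\big).$$

Since $\arcsin$ is increasing and convex on $[0,1]$,

$$\sum_f\arcsin\kappa_f\le3\arcsin(\tfrac12+t)+\arcsin(\tfrac12-9t)+2\arcsin3t .$$

The right side is convex in $t$ and equals $2\pi/3$ at $t=0$. At $t=\frac1{24}$ it equals $3(\arcsin\frac{13}{24}+\arcsin\frac18)$. This is less than $2\pi/3$, because the sine of the bracket is

$$\frac{13\sqrt{63}+\sqrt{407}}{192}<0.6425<\sin40^\circ .$$

The inequality is thus strict in this case. ∎

By (a), the angles are smooth functions of the squared lengths in a neighborhood of $[3,4]^6$. The inequalities of Lemma 1 therefore hold up to errors $O(\delta)$ for the tetrahedra of an admissible configuration.

### B. Coordination Shells

The *link* of $x$ is the graph on the unit sphere whose vertices are the directions of the bonds at $x$. Two vertices are joined by the shorter great-circle arc when the corresponding neighbors are bonded. Up to $O(\delta)$, the law of cosines gives

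$$\tfrac13\le u\cdot u'\le\tfrac58\ \text{ for joined vertices},\qquad u\cdot u'\le0\ \text{ otherwise}.\tag{5}$$

Caps of radius $\frac12\arccos\frac58-O(\delta)$ about the vertices are disjoint. Comparing areas gives $Z_x\le20$. This count uses only that all distances are at least $1-\delta$.

Every point of the cap having an arc as its diameter lies within $\arccos\frac23+O(\delta)$ of an end of that arc. Since $\frac23>\frac58$, the cap contains no other vertex. It follows that *each point of an arc is closer to one of its ends than to any other vertex*. In particular, arcs do not cross.

The small triangle bounded by a 3-cycle contains no further vertex. Indeed, by (5) such a vertex would see each side under an angle with cosine at least $(\frac13-\frac{25}{64})/\frac{39}{64}-O(\delta)>-\frac12$, and the three angles could not sum to $2\pi$.

Each tetrahedron at $x$ thus gives a triangular face of the link, of area $\Omega_x(\tau)$. Call $x$ *closed* if these are all the faces, and *open* otherwise.

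**Lemma 2.** *In an admissible configuration,*

$$\frac\pi3(14-Z_x)\ \ge\ \sum_{\tau\ni x}\Big(\Omega_x(\tau)-\frac\pi6\Big)+0.04\cdot\mathbf 1_{x\text{ open}} .\tag{6}$$

*Proof.* We compute at $\delta=0$. For small $\delta$ one replaces the radius $45^\circ$ below by $45^\circ-O(\delta)$. All constants then change by $O(\delta)$, which the margins absorb.

If $Z_x\le4$, there are at most four tetrahedra, each with $\Omega_x\le\pi/2$ by Lemma 1(a), and (6) is clear. Assume $Z_x\ge5$.

Let a face $f$ have area $|f|$, Euler characteristic $\chi_f$, and $k_f$ sides counted with multiplicity. Put $\varepsilon_f=|f|-\frac\pi6(k_f-2\chi_f)$. Euler's formula gives $\sum_f(k_f-2\chi_f)=2Z_x-4$, and hence

$$\sum_f\varepsilon_f=\frac\pi3(14-Z_x).$$

For the face of a tetrahedron, $\varepsilon_f=\Omega_x(\tau)-\pi/6$. It remains to show that $\varepsilon_f>0.05$ for every other face.

Such a face is a quadrilateral with unjoined diagonals, a disk with $k_f\ge5$, or a region with $\chi_f\le0$. Any other disk would be the exterior of a tree with at most two arcs, of one small triangle, or of two adjacent small triangles. This would force $Z_x\le4$.

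*Quadrilaterals.* Let the vertices be $u_1,\dots,u_4$ and the side lengths $\theta_j$. Stokes' theorem gives

$$|f|\ge\Big|\int_fu\,\mathrm dA\Big|=\frac12\Big|\sum_j\frac{\theta_j}{\sin\theta_j}\,u_j\times u_{j+1}\Big| .$$

Put $p=u_1-u_3$ and $q=u_2-u_4$, so that $\sum_ju_j\times u_{j+1}=p\times q$. By (5), $|p|^2,|q|^2\ge2$ and $|p\cdot q|\le\frac7{12}$. Hence $|p\times q|>1.913$.

Each $u_j\times u_{j+1}$ has a positive component along $p\times q$. For $j=1$,

$$(u_1\times u_2)\cdot(p\times q)=(u_1\cdot p)(u_2\cdot q)-(u_1\cdot q)(u_2\cdot p)\ge1-(\tfrac7{24})^2,$$

and the other cases follow cyclically. Since $\theta_j\ge\arccos\frac58$, we have $\theta_j/\sin\theta_j>1.1473$. Thus $|f|>1.0973$ and $\varepsilon_f>0.05$.

*Larger faces.* By the Gauss–Bonnet formula, the corner angles of $f$ sum to $|f|+\pi(k_f-2\chi_f)$. An isolated vertex counts as a corner of angle $2\pi$.

At a corner with vertex $u$, take the sector of radius $45^\circ$ and keep the points that are closer to $u$ than to any other vertex. These sets are disjoint. They lie in $f$ by the italicized property of arcs.

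Vertices not joined to $u$ remove nothing from the sector. A joined vertex removes only points with $\tan\rho\cos\psi\ge\sqrt{3/13}$, where $\rho$ is the distance from $u$ and $\psi$ is the azimuth measured from the joining arc. The arc nearest in azimuth is always one of the two bounding the corner. The loss per corner is therefore at most two halves of the cap segment defined by this inequality. That segment has area

$$K=\pi-2\arcsin\sqrt{3/8}-\sqrt2\arccos\sqrt{3/13}<0.3107 .$$

Isolated vertices lose nothing, so

$$|f|\ge\big(1-2^{-1/2}\big)\big[\,|f|+\pi(k_f-2\chi_f)\big]-Kk_f .$$

Solving for $|f|$ yields

$$\varepsilon_f\ge\big(\sqrt2-\tfrac76\big)\pi\,(k_f-2\chi_f)-\sqrt2Kk_f .$$

The coefficient of $k_f$ exceeds $0.338$, and that of $-\chi_f$ lies between $1.55$ and $1.56$. For a disk with $k_f\ge5$ this gives $\varepsilon_f>0.13$. For $\chi_f\le0$, either $k_f\ge1$ or $\chi_f=2-Z_x\le-3$, and the bound is larger still. ∎

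### C. The Mean Coordination Number

Call $x$ *regular* if it is closed and its link is combinatorially that of the bcc star. Otherwise call it *irregular*.

At a regular site, every tetrahedron contains a bond at $x$ shared by exactly four tetrahedra. The four dihedral angles at this bond sum to $2\pi$, and each is at most $\pi/2+O(\delta)$. Each therefore equals $\pi/2+O(\delta)$. By Lemma 1(a), *every tetrahedron with a regular vertex is within $O(\delta)$ of a bcc tetrahedron*, with the fourfold bond long.

**Lemma 3.** *There is an absolute $\gamma_0>0$ such that every finite admissible configuration with $n$ irregular sites satisfies*

$$\sum_x(14-Z_x)\ge\gamma_0n .$$

*Proof.* We first claim that there is an absolute $\eta>0$ such that, for small $\delta$, every closed irregular site belongs to a tetrahedron with $\Omega(\tau)\ge2\pi/3+\eta$.

Suppose not, and take a sequence of counterexamples with $\delta,\eta\to0$. Pass to a subsequence with a fixed link graph and convergent neighbor positions. By Lemma 1(b), the limit consists of exact bcc tetrahedra.

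The limiting link then tiles the sphere by triangles with angles $90^\circ,60^\circ,60^\circ$, the right angle being at the long bond. Triangles sharing a side are mirror images. The link is thus generated by reflections of one triangle and is the bcc link. This contradicts irregularity and proves the claim.

Now sum (6) over the irregular sites; regular sites have $Z_x=14$. Each site belongs to a bounded number of tetrahedra.

- A tetrahedron with a regular vertex contributes $O(\delta)$.
- A tetrahedron with four irregular vertices contributes $\Omega(\tau)-2\pi/3\ge-C\delta$.

The tetrahedra supplied by the claim are of the second kind when $\delta$ is small, and each serves at most four sites. The total is therefore at least $[\min(0.04,\eta/4)-C\delta]\,n$. ∎

For $\delta=0$ this is a purely geometric statement. If all distances lie in $[1,\ell_2]\cup[\ell_3,\infty)$, the mean coordination number is at most 14, the value attained by bcc.

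### D. Elastic Energy

Each bond $e$ in the star of a regular site is either short ($i=1$) or long ($i=2$). Let $r_e$ be its length, and put $\Delta_e=r_e-r_i$ and $\xi_e=r_e^2-r_i^2$. Both are $O(\delta)$.

Let $Q_x=\sum\Delta_e^2$, summed over the 50 bonds of the star of $x$. The star can be built by gluing its tetrahedra one at a time, and each new vertex depends smoothly on the bond lengths. After a rigid motion, it therefore differs from the bcc star by $O(Q_x^{1/2})$.

Let $V_x$ be the Voronoi volume of $x$, and define

$$\Psi_x=\tfrac12\sum_{e\ni x}\Phi(r_e)+PV_x-h .$$

**Lemma 4.** *In a finite admissible configuration with $n$ irregular sites,*

$$\sum_{x\text{ regular}}\Psi_x\ \ge\sum_{x\text{ regular}}Q_x-C\delta n .$$

*Proof.* For the step potential, $\Psi_x=Q_x=0$. Assume now (C1)–(C3).

The Voronoi cell of a regular site is determined by its 14 neighbors, and its volume is smooth in their positions. Let $F_1,F_2$ be the areas of the ideal faces bisecting short and long bonds. A radial displacement of a neighbor shifts its face by half that displacement. A transverse displacement tilts the face about its centroid and has no first-order effect. Thus

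$$V_x=v+\tfrac12\sum_{e\ni x}F_i\Delta_e+O(Q_x),\qquad 4F_1r_1+3F_2r_2=3v .$$

By (C3),

$$\Psi_x\ge\sum_{e\ni x}\alpha_i\xi_e+\tfrac12\delta^{-1/4}\sum_{e\ni x}\Delta_e^2-CQ_x,\qquad\alpha_i=\frac{\Phi'(r_i)+PF_i}{4r_i}.\tag{7}$$

Condition (C2) says that $8\alpha_1r_1^2+6\alpha_2r_2^2=0$. Since $8r_1^2=6r_2^2$, we have $\alpha_2=-\alpha_1=O(1)$. The first sum in (7) is therefore $\alpha_1Y_x$, where

$$Y_x=\sum_{\text{short }e\ni x}\xi_e-\sum_{\text{long }e\ni x}\xi_e .$$

We show that this linear term cancels on summation. Any six points satisfy the identity

$$\sum_{j=1}^4\big(|x-z_j|^2+|y-z_j|^2-|z_j-z_{j+1}|^2\big)-2|x-y|^2=\tfrac12\Big|\sum_jz_j-2x-2y\Big|^2-\tfrac12|z_1-z_2+z_3-z_4|^2 .\tag{8}$$

Apply it to a long bond $xy$ and the four common neighbors $z_j$, in cyclic order. Both vectors on the right vanish in the ideal star, so the right side is $O(Q_x)$.

For $\tau\ni x$, let $e$ be the long edge of $\tau$ at $x$ and $e'$ its other long edge. Put

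$$w(x,\tau)=\tfrac12\sum_{\text{short }f\subset\tau}\xi_f-\tfrac12\xi_e-\xi_{e'},\qquad \tilde w(x,\tau)=\tfrac16\sum_{\text{short }f\subset\tau,\ f\ni x}\xi_f-\tfrac14\xi_e .$$

Summing $w$ over the four tetrahedra around $e$ gives the left side of (8). Hence $\sum_{\tau\ni x}w=O(Q_x)$. Short and long bonds at $x$ lie in six and four tetrahedra respectively, so $\sum_{\tau\ni x}\tilde w=Y_x$.

Summing instead over the four vertices of one tetrahedron gives

$$\sum_{x\in\tau}w=2\sum_{\text{short}}\xi-3\sum_{\text{long}}\xi=6\sum_{x\in\tau}\tilde w .$$

The differences $\tilde w-w/6$ thus cancel on every tetrahedron with four regular vertices. The $O(n)$ tetrahedra with both kinds of vertex contribute $O(\delta)$ each. Consequently

$$\Big|\sum_{x\text{ regular}}Y_x\Big|\le C\sum_{x\text{ regular}}Q_x+C\delta n .$$

Finally, each bond lies in a bounded number of stars, and only $O(n)$ bonds have no regular end. Therefore

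$$\sum_{x\text{ regular}}Q_x\le C\sum_{x\text{ regular}}\sum_{e\ni x}\Delta_e^2+C\delta^2n .$$

Insert the last two estimates in the sum of (7). The lemma follows once $\delta^{-1/4}$ is large enough. ∎

## IV. Results

### A. The Enthalpy Bound

Let $U(X)$ be the total pair energy of a finite configuration $X$, and $V(X)$ the volume of its convex hull.

**Theorem.** *There are absolute constants $\delta_0,\gamma>0$ and $P_0\in(0,\frac12]$ with the following property. Let $0\le P\le P_0$, and let $\Phi$ be the step potential or satisfy (C1)–(C3) with $\delta\le\delta_0$. Then every configuration $X$ of $N$ points in $\mathbb R^3$ obeys*

$$W(X):=U(X)+PV(X)-Nh\ \ge\ \gamma\sum_{x\in X}s(x)^2 .\tag{9}$$

*In particular, (9) holds throughout $[0,P_0]$ for the Dzugutov potentials (1)–(2) with $B\ge15$ and $m\ge m_0(B)$, and on an open set of parameters.*

*Proof.* We first make $X$ admissible by deleting particles. Deletion never increases $V$, and $-h\ge7-7\delta-Pv$.

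*Core overlaps.* For the step potential these have infinite energy. Otherwise, let $k$ be the largest number of particles at distance less than $1-\delta$ from one particle, counting that particle itself. Suppose $k\ge2$, and let $x$ attain the maximum.

The ball of radius $\ell_2+\delta$ about $x$ is covered by $C$ sets of diameter less than $1-\delta$, each containing at most $k$ particles. The interaction energy of $x$ is thus at least $(k-1)/\delta-Ck>0$. Deleting $x$ lowers $W$ by at least $-h>6$. Repeat until $k=1$.

*Barrier pairs.* Each particle now has at most 20 partners within distance $\ell_2+\delta$. If it has a partner in the barrier, its interaction energy is at least $14-20(1+\delta)$. Deleting it lowers $W$ by at least $1-27\delta-Pv\ge\frac12$.

After $n_0$ deletions in all, we reach an admissible configuration $X'$ with

$$W(X)\ge W(X')+n_0/2 .$$

*The admissible configuration.* Unbonded pairs of $X'$ have nonnegative energy. The Voronoi cell of a regular site lies within distance $0.7$ of it, while the convex hull of its neighbors contains the ball of radius $0.8$ about it. Hence $V(X')\ge\sum_{\text{regular}}V_x$.

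At an irregular site,

$$\tfrac12\sum_{e\ni x}\Phi(r_e)-h\ge\tfrac12(14-Z_x)-17\delta-Pv .$$

Lemmas 3 and 4 now give

$$W(X')\ge\big(\tfrac12\gamma_0-Pv-C\delta\big)n+\sum_{x\text{ regular}}Q_x\ \ge\ \tfrac14\gamma_0n+\sum_{x\text{ regular}}Q_x ,$$

provided $P_0$ and $\delta_0$ are small.

A regular site with no deleted particle within distance $3/2$ has $s(x)^2\le CQ_x$. The other particles of $X$ number at most $n+Cn_0$, and each has $s\le1$. This proves (9). ∎

### B. Ground-State Structures

Consider infinite configurations with positive density and a positive minimal distance. Their enthalpy per particle is defined as the lower limit of $(U+P\,\mathrm{vol})/N$ over large concentric balls. No periodicity is assumed.

**Corollary 1.** *Under the hypotheses of the Theorem:*

1. *Every such configuration has enthalpy per particle at least $h$.*
2. *The only periodic configuration attaining $h$ is the bcc lattice with nearest-neighbor distance $r_1$, up to rigid motions.*
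3. *If a fraction $\varphi$ of the Voronoi cells are not combinatorially truncated octahedra, the enthalpy per particle is at least $h+\gamma s_0^2\varphi$. In particular, all Frank–Kasper crystals and quasicrystals lie at least $\gamma s_0^2$ above bcc.*
4. *At $P=0$, an $N$-particle energy minimizer has $s(x)<s_0$ for all but $O(N^{2/3})$ particles.*

*Proof.* Apply (9) in large balls. The boundary layer contains a vanishing fraction of the particles, so items 1 and 3 follow.

In a periodic configuration attaining $h$, every site has $s(x)=0$. The stars of bonded sites share a tetrahedron, and one tetrahedron determines a bcc lattice. The configuration therefore contains a whole bcc lattice. Any additional particle would lie within distance $3/2$ of a lattice site, contradicting $s=0$. This proves item 2.

For item 4, compare with a nearly cubic bcc block, whose energy is $Nh+O(N^{2/3})$. ∎

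Item 3 is uniform over all tilings, all approximants, and all relaxations that preserve the Frank–Kasper coordination.

### C. Finite-Temperature Phases

Consider the isothermal–isobaric ensemble in a cubic box of variable volume $V$, with weight $e^{-(U+PV)/T}\,\mathrm dx_1\cdots\mathrm dx_N\,\mathrm dV/N!$.

**Corollary 2.** *For the Dzugutov potentials of the Theorem, with $0<P\le P_0$ and $T\le\frac1{10}$,*

$$\limsup_{N\to\infty}\Big\langle\frac1N\sum_xs(x)^2\Big\rangle\le C\,T\ln\frac1T ,$$

*where $C$ now depends on $\Phi$ and $P$.*

*Proof.* Put $\mathcal W=U+PV-Nh$, which is at least $\gamma\sum s(x)^2$ by (9). Let $\Xi(T)$ be the partition function with weight $e^{-\mathcal W/T}$.

The treatment of core overlaps above gives $U\ge-11N$. Integrating over the positions and the volume yields $\Xi(1)\le e^{CN}P^{-N-1}$.

For a lower bound, place one particle within distance $T$ of each site of a bcc block. Let $V$ range over a unit interval at $Nv+O(N^{2/3})$, large enough to contain the block. On this set $\mathcal W\le C(TN+N^{2/3})$, so

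$$\Xi(T)\ge T^{3N}e^{-C(N+N^{2/3}/T)} .$$

Jensen's inequality gives $(T^{-1}-1)\langle\mathcal W\rangle\le\ln[\Xi(1)/\Xi(T)]$, and the claim follows. ∎

For these potentials, entropy therefore cannot stabilize the σ-phase or a Frank–Kasper quasicrystal below a positive temperature. Roth and Denton [3] had to postulate a low-temperature bcc region, because their perturbation theory is unreliable there.

## V. Discussion and Conclusions

Within Dzugutov's functional form, the low-pressure conclusion of Ref. [3] is now a theorem about all configurations. The mechanism is geometric. A single site may have more than 14 neighbors only if its tetrahedra have, on average, solid angles below $\pi/6$ at that site. By Lemma 1, the other vertices of those tetrahedra must make up the difference. The barrier ensures that gaps in a coordination shell cannot help.

The result has three limitations.

First, it does not cover Dzugutov's numerical parameters, for which $m=16$ and the barrier height is about $0.8$ times the well depth. We need a barrier about 15 times the depth and a large $m$. We have not evaluated $m_0$, $P_0$ or $\gamma$.

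Second, we do not identify the high-pressure ground state. Some restriction on $P$ is necessary. As $m\to\infty$, the fcc crystal with spacing $r_0$ has enthalpy $-6+3B+P/\sqrt2+o(1)$, whereas every bcc crystal has at least $-7+4P/(3\sqrt3)-o(1)$. Thus fcc lies below bcc at any fixed $P\ge16(3B+1)$ once $m$ is large. Other phases may intervene, as the search in Ref. [5] suggests for the original potential.

Third, Corollary 2 establishes local bcc order, not long-range order.

Extending the bound to lower barriers is the natural next step toward the original potential.

## Appendix

We verify (C1)–(C3) for the parameters (2), with $B$ and $\delta$ fixed and $m\to\infty$. Note that $r_0\to1$, $a\to\ell_2$ and $b\to\ell_3$. For $u=a-r>0$,

$$\Phi=-1+Ar^{-m}e^{-c/u}+AB\big(1-e^{-c/u}\big)-B\big(1-e^{-d/(b-r)}\big).\tag{A1}$$

The last term and its first two derivatives are $O(m^{-4})$ on $(0,a]$. For $r\ge a$ we have $\Phi\ge0$, and $\Phi\to B$ uniformly on $[a,\ell_3-\delta]$. The inequalities in (C1) follow.

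*Equilibrium.* Put $r_1=r_0+z/m$ with $0\le z\le\frac12$. Then $a-r_2=\ell_2(1-z)/m$. Uniformly in $z$,

$$\Phi(r_i)\to-1,\qquad\Phi'(r_1)\to-e^{-z},\qquad\Phi'(r_2)\to\frac3{4(1-z)^2}.$$

The left side of the equilibrium condition therefore tends to

$$-4e^{-z}+\frac{3\sqrt3}{2(1-z)^2}+\frac{4P}{\sqrt3}.$$

For $0\le P\le\frac12$, this is below $-0.2$ at $z=0$ and positive at $z=\frac12$. Hence there is a root $z$, bounded away from zero. This proves (C2). It also gives $b<\ell_3r_1$, which completes (C1).

*Stiffness.* For $u\ge c$, the second derivatives of the two middle terms of (A1) sum to at least

$$Ae^{-c/u}\big[m^2r^{-m-2}+(B-2r^{-m})\,c/u^3\big].$$

If $r\ge1$, then $B-2r^{-m}\ge B/2$. If $r<1$, then $u>0.15$, and the negative term is absorbed by half of the first. For large $m$ we obtain

$$\Phi''\ge\tfrac16\big(Am^2r^{-m-2}+m^{-2}u^{-3}\big)>0\qquad(r\le a-c).$$

In particular, $\Phi''\ge m/20$ within distance $1/(4m)$ of $r_1$ and of $r_2$. By convexity, for all $r\le a-c$,

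$$\Phi(r)-\Phi(r_i)-\Phi'(r_i)(r-r_i)\ge\min\Big(\frac m{40}(r-r_i)^2,\ \frac{|r-r_i|}{160}\Big).$$

This implies (C3) in that range when $\delta\le160^{-4}$ and $m\ge40\,\delta^{-1/4}$. For $a-c<r\le r_i+\delta^{1/2}$ we have $\Phi>1$, while the right side of (C3) is negative.

*Openness.* The exponent $m$ may be any large real number. All of these estimates survive if $A,B,a,b,c,d$ are multiplied by independent factors $1+O(m^{-3})$. The conditions therefore hold on a nonempty open subset of the seven-dimensional parameter space.
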